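\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\pf}{\noindent{\em Proof: }}
\def\qed{\hfill $\Box$ \vskip .15 in}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title{\bf Perfect Lee Codes Do Not Exist\\ in Large Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A perfect Lee code of radius $e$ is a tiling of $\Z^n$ by $\ell_1$-balls of radius $e$. Golomb and Welch conjectured in 1970 that there are none with $n\ge3$ and $e\ge2$. Earlier results exclude radii which are large compared with $\sqrt n$, or assume linearity or special dimensions. Here, we compare a local count of codewords with an exactly solvable model, and deduce that there is no such code when $e\ge3$ and $n\ge Ce$, where $C$ is an absolute constant. A separate argument settles the case $e=2$ for every $n\ge3$. Consequently, the conjecture holds for all radii in every sufficiently large dimension, and at most finitely many pairs $(n,e)$ can violate it.\\
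\\
MSC Primary 94B25, 52C22; Secondary 05B45, 05E05
\end{abstract}

\section{Introduction}

For $v\in\Z^n$, let $|v|=\sum|v_i|$ be its \emph{weight}, and put $B=\{v:|v|\le e\}$. A set $\C\subseteq\Z^n$ is a \emph{perfect $e$-code} if the balls $c+B$, $c\in\C$, partition $\Z^n$. Its elements are \emph{codewords}, and any two of them are at distance at least $2e+1$. The code is \emph{linear} if it is a subgroup. We assume neither linearity nor periodicity. Perfect $e$-error-correcting codes in the Lee metric over $\Z/q\Z$, $q\ge 2e+1$, lift to perfect $e$-codes, so our results apply to them as well.

Golomb and Welch \cite{GW} constructed perfect codes for $e=1$ and for $n\le2$, and conjectured that no other parameters occur. They proved the conjecture for fixed $n$ and large $e$. Post \cite{Post} made this explicit, and Lepist\"o \cite{Lep} reached radii of order $\sqrt n$ for codes over finite alphabets. Horak and Kim \cite{HK} removed the periodicity assumption from these two results; their paper also surveys the problem. We will use the following.

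\begin{thm}
\label{known}
There is no perfect $e$-code in $\Z^n$ in any of these cases:
\begin{enumerate}
\item[{\rm (i)}] {\rm (\cite{GW})} $n\ge3$ and $e$ is sufficiently large in terms of $n$;
\item[{\rm (ii)}] {\rm (\cite{Horak})} $3\le n\le5$ and $e\ge2$;
\item[{\rm (iii)}] {\rm (\cite{HK,Lep})} $n\ge876$ and $e\ge\sqrt{2n+40}$.
\end{enumerate}
\end{thm}

Much less is known when $n$ is large compared with $e$. For $e=2$, Horak \cite{Horak6} excluded $n=6$, and Kim \cite{Kim} excluded certain $n$ for which $|B|$ is prime. Linear codes in various families of dimensions were excluded by Zhang and Ge \cite{ZG} and by Qureshi \cite{Q}. Leung and Zhou \cite{LZ} proved that there is no \emph{linear} perfect $2$-code for $n\ge3$. To our knowledge, there was no radius $e\ge2$ for which the conjecture had been proved in all large dimensions. By contrast, the corresponding problems for tight block designs \cite{Xiang} and perfect codes in the Johnson scheme \cite{EZZ} are now solved.

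Our starting point is a congruence, obtained by the neighbour count familiar from Johnson's bound \cite{Johnson}. Let $r(v)$ be the number of nonzero entries of $v$, and call $\sigma(v)=|v|-r(v)$ the \emph{surplus} of $v$. A \emph{boundary point} is a point at distance exactly $e$ from a codeword. Define
$$Z(x)=\sum_{c\in\C,\ |c-x|\in\{e,e+1\}}\sigma(c-x).$$
Observe that $Z\ge0$, and that $Z$ vanishes off the boundary points.

\begin{prop}
\label{cong}
If $x$ is a boundary point of a perfect $e$-code in $\Z^n$, then $Z(x)\equiv e-2n \pmod{e+1}$.
\end{prop}
\pf
There is one codeword at distance $e$ from $x$. Suppose there are $K$ at distance $e+1$. The balls about these codewords partition the $2n$ neighbours of $x$, and the ball about $c$ contains $r(c-x)$ of them. Hence $Z(x)=e+(e+1)K-2n$.
\qed

Our use of this loosely resembles the way that Dukes and Short-Gershman \cite{DS}, following Bannai \cite{Bannai}, treat tight designs. They compare integer quantities, the intersection numbers, with a solvable model, the zeros of a Hermite polynomial. An error bound which is uniform in the remaining parameter then leaves no room for an integer. Here the integer is $Z(x)$, and the model is a fractional solution of the covering equations near a codeword. The error is controlled by inverting the complete symmetric function $h_e$, which is a multivariate form of the Hermite polynomial.

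Section 2 constructs the model and bounds the error. Section 3 excludes $e\ge3$ with $n\ge Ce$ (Theorem~\ref{main}). Section 4 excludes $e=2$ (Theorem~\ref{two}) and draws the conclusion for large dimensions (Corollary~\ref{final}). Two small tables are given in the appendices. No computer calculation is used.

\section{The model and the error bound}

\subsection{Notation}

Assume that $\C$ is a perfect $e$-code, and let $f$ be its indicator function. Put
$$N=2n\quad\text{and}\quad X=N/e.$$
Let $S_j$ be the set of vectors of weight $j$, and $s_j=|S_j|$. The \emph{shape} of $v$ is the partition formed by the nonzero $|v_i|$, and the surplus of a shape is that of its vectors. Write $y\preceq v$ if each $y_i$ lies between $0$ and $v_i$, inclusive. Exactly $2^r\binom nr\binom{j-1}{r-1}$ vectors of $S_j$ have $r$ nonzero entries.

Fix a translation-invariant mean $\E$ on bounded functions on $\Z^n$, for instance a limit along an ultrafilter of averages over large cubes. Then $\E f=1/|B|$.

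In Sections 2 and 3 we assume that $e\ge3$ and $X\ge X_0$, where $X_0\ge8$ is a sufficiently large absolute constant. We write $a\lesssim b$ if $|a|\le c^e b$ for an absolute constant $c$. Thus a quantity which is $\lesssim X^{-e/7}$ can be made arbitrarily small, uniformly in $e$, by the choice of $X_0$. The symbol $O(\cdot)$ is used only for $e\in\{3,4\}$.

Translating, suppose $0\in\C$. Every vector $y$ of weight $e+1$ or $e+2$ lies in the ball of exactly one codeword $v$, and $2e+1\le|v|\le|y|+e$. By parity, $|v-y|\le e$ is then equivalent to $y\preceq v$. So $\varphi=f$ satisfies the \emph{covering equations}
\begin{align}
\label{E1}
\sum_{v\succeq y,\ |v|=2e+1}\varphi(v)&=1\qquad(y\in S_{e+1}),\\
\label{E2}
\sum_{v\succeq y,\ |v|\in\{2e+1,2e+2\}}\varphi(v)&=1\qquad(y\in S_{e+2}).
\end{align}
For a function $\varphi$ on $S_{2e+1}\cup S_{2e+2}$ and $u\in S_e\cup S_{e+1}$, define
$$Y_\varphi(u)=\sum_{v\succeq u,\ |v-u|\in\{e,e+1\}}\varphi(v)\,\sigma(v-u).$$
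Every such $u$ is a boundary point. Separating the contribution of the codeword $0$, we have
\begin{equation}
\label{ZY}
Z(u)=\sigma(u)+Y_f(u).
\end{equation}

\subsection{Codewords of large surplus}

The following dilation lemma is due to Tijdeman \cite{Tij} in dimension one; see \cite{HK} for its use with Lee codes. It holds for every $e$.

\begin{lemma}
\label{dilate}
If a positive integer $a$ is coprime to $|B|$, then the sets $c+aB$, $c\in\C$, partition $\Z^n$.
\end{lemma}
\pf
Let $A$ be any finite set with $1_A*f=1$, and let $p$ be a prime not dividing $|A|$. Then $1_{pA}*f\equiv 1_A^{*p}*f=|A|^{p-1}\equiv1\pmod p$, so $1_{pA}*f\ge1$. Since $1_A*(1_{pA}*f)=|A|$, equality holds everywhere. Apply this to each prime factor of $a$ in turn.
\qed

Note that $|B|$ is odd. Hence no two codewords differ by $2w$ with $0<|w|\le2e$.

\begin{lemma}
\label{tail}
Let $W\in\{2e+1,2e+2\}$ and $V=W-e$.
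\begin{enumerate}
\item[{\rm (i)}] The number of codewords of weight $W$ and surplus at least $\lfloor V/2\rfloor$ is $\lesssim X^{\lceil V/2\rceil}$.
\item[{\rm (ii)}] If $e=3$, there are $O(N^2)$ codewords of weight $8$ and surplus at least $3$.
\item[{\rm (iii)}] If $e=4$, there are $O(N^2)$ codewords of weight $9$ and surplus at least $3$, or of weight $10$ and surplus at least $4$, apart from those of shape $\alpha=(2^3,1^3)$ or $\beta=(3,2^2,1^3)$.
\end{enumerate}
\end{lemma}
\pf
Given a codeword $v$ of weight $W$, form $y\preceq v$ of weight $V$ by taking the entries of $v$ in decreasing order of absolute value, the last one possibly only in part. Since $y\in v+B$, the map $v\mapsto y$ is injective. If $y$ uses an entry with $|v_i|=1$, then $\sigma(y)=\sigma(v)$. Otherwise all but the last of its nonzero entries have absolute value at least 2. In the setting of (i), both alternatives give $r(y)\le\lceil V/2\rceil$. The bound follows because $2^r\binom nr\le N^r/r!\le3^eX^r$.

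In (ii) and (iii), the same argument gives $r(y)\le2$ unless the second alternative holds with $y$ of shape $(2,2,1)$, $(2,2,2)$ or $(3,2,1)$. Then $v$ has one of the shapes
$$(2^3,1^2),\ (2^4),\ (2^4,1),\ (2^4,1^2),\ (2^5),\ (3,2^3,1),\ \alpha,\ \beta.$$
The first six have at most two odd entries. By Lemma~\ref{dilate}, the shapes with no odd entry do not occur. In the other four, the even entries have total weight at most $2e$, so Lemma~\ref{dilate} shows that $v$ is determined by its odd entries.
\qed

\subsection{The model}

We now solve the covering equations by a function which depends only on $|v|$ and $r(v)$. If $r(y)=r\ge1$, then the sum of $\Phi(r(v))$ over all $v\succeq y$ of weight $|y|+j$ equals
$$D_j\Phi(r)=\sum_{k=0}^j2^k\binom{n-r}{k}\binom{j+r-1}{j-k}\Phi(r+k).$$
Comparing coefficients of $\Phi(r+k)$ gives
\begin{equation}
\label{rec}
(j+1)D_{j+1}\Phi(r)=(j+r)D_j\Phi(r)+(N-2r)D_j\Phi(r+1).
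\end{equation}
Put $\Phi_1(p)=\Phi_2(p)=0$ for $p\le e$, and determine the later values from the triangular systems
\begin{align*}
D_e\Phi_1(r)&=1 &&(1\le r\le e+1),\\
D_e\Phi_2(r)&=1-\omega(r) &&(1\le r\le e+2),
\end{align*}
where $\omega(r)=D_{e-1}\Phi_1(r)$. Let $f_0(v)=\Phi_1(r(v))$ on $S_{2e+1}$ and $f_0(v)=\Phi_2(r(v))$ on $S_{2e+2}$. By construction, $f_0$ satisfies (\ref{E1}) and (\ref{E2}).

\begin{prop}
\label{model}~
\begin{enumerate}
\item[{\rm (i)}] We have $\omega(1)=0$, and $\frac1{2X}\le\omega(r)\le\frac2X$ for $2\le r\le e+2$.
\item[{\rm (ii)}] We have $Y_{f_0}(u)=e$ for $u\in S_e$, and $Y_{f_0}(u)=e-\omega(r(u))$ for $u\in S_{e+1}$.
\item[{\rm (iii)}] The sum of $|f_0(v)|$ over vectors with $r(v)=p$ is $\lesssim X^{p-e}$.
\end{enumerate}
\end{prop}
\pf
(i) The value $\omega(1)$ involves only $\Phi_1(p)$ with $p\le e$. By (\ref{rec}),
\begin{equation}
\label{omega}
(e-1+r)\,\omega(r)+(N-2r)\,\omega(r+1)=e\qquad(1\le r\le e+1).
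\end{equation}
Since $N/2\le N-2r\le N$ and $X\ge8$, the bounds follow by induction.

(ii) Let $r=r(u)$. There are $N-r$ vectors $y\succeq u$ of weight $|u|+1$, and a given $v\succeq u$ lies above $r(v-u)$ of them. Summing the covering equations over these $y$ gives $\sum f_0(v)\,r(v-u)=N-r$, with the same range of summation as in $Y_{f_0}(u)$.

If $|u|=e$, it follows from (\ref{rec}) that
$$Y_{f_0}(u)=(e+1)D_{e+1}\Phi_1(r)-(N-r)=e.$$
If $|u|=e+1$, then (\ref{E1}), (\ref{rec}) and (\ref{omega}) give
\begin{align*}
Y_{f_0}(u)&=e+(e+1)D_{e+1}\Phi_2(r)-(N-r)\\
&=e+(e+r)(1-\omega(r))+(N-2r)(1-\omega(r+1))-(N-r)\\
&=e-\omega(r).
\end{align*}

(iii) Both systems have the form $D_e\Phi(r)=b(r)$ with $0\le b(r)\le1$. Write $(n)_p$ for the falling factorial, and put $\chi(p)=2^p(n)_p\Phi(p)/(p-1)!$. The system becomes
$$\sum_{k=0}^e\binom ek\chi(r+k)=R(r),\qquad R(r)=\frac{e!\,2^r(n)_r\,b(r)}{(e+r-1)!}\le eX^r.$$
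With $R(r)=0$ for $r\le0$, its solution is $\chi(p)=\sum_{i\ge0}\binom{-e}{i}R(p-e-i)$. So $\chi(p)\lesssim X^{p-e}$ for $p\le2e+2$. The sum of $|f_0(v)|$ over $v\in S_W$ with $r(v)=p$ is $|\chi(p)|\binom{W-1}{p-1}/p$, and the claim follows.
\qed

The important feature of (ii) is that $Y_{f_0}$ falls slightly \emph{below} $e$ on $S_{e+1}$.

\subsection{Dividing by $h_e$}

Let $m_\lambda$, $h_j$ and $p_j$ be the monomial, complete and power sum symmetric functions. Their relevance is that the coefficient of $m_\lambda$ in $gh_j$ adds up the coefficients of $g$ over all $y\preceq v$ of weight $|v|-j$, where $v$ has shape $\lambda$.

\begin{lemma}
\label{divide}
Let $W\in\{2e+1,2e+2\}$, and let $k\ge1$ satisfy $2(k-1)\le W-e$. For each partition $\lambda$ of $W$ there is a symmetric function $g$, homogeneous of degree $W-e$, such that
\begin{enumerate}
\item[{\rm (i)}] $m_\lambda-gh_e$ involves only $m_\mu$ with $\mu$ of surplus at least $k$; and
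\item[{\rm (ii)}] all monomial coefficients of $m_\lambda-gh_e$ and of $gh_{e-1}$ are $\lesssim1$.
\end{enumerate}
\end{lemma}
\pf
Put $L=6e$. Consider real formal series in the variables $p_1^{\pm1},p_2,p_3,\dots$. Give $\prod p_i^{a_i}$ the norm $L^{\sum a_i}$ and the surplus $\sum(i-1)a_i\ge0$. The series of finite weighted $\ell_1$-norm form a Banach algebra.

We first show that $h_e$ is invertible. Newton's identity $jh_j=\sum_ip_ih_{j-i}$ shows that the ratios $\rho_j=jh_j/(p_1h_{j-1})$ satisfy $\rho_1=1$ and
$$\rho_j=1+\sum_{i=2}^j\frac{p_i}{p_1}\prod_{a=1}^{i-1}\frac{j-a}{p_1\rho_{j-a}}.$$
Suppose that $j\le e$ and that the earlier ratios have inverses of norm at most 2. Then each factor of the product has norm at most $2e/L=1/3$. So $\|\rho_j-1\|\le1/2$, and $\|\rho_j^{-1}\|\le2$. By induction,
$$\|h_e^{-1}\|\le e!\,(2/L)^e\le1.$$

Next, $\|h_j\|=\binom{L+j-1}{j}\lesssim1$ for $j\le e$. Suppose $\lambda$ has $\ell$ parts, with multiplicities $n_1,n_2,\dots$. M\"obius inversion over the set partitions of these parts gives
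$$\|m_\lambda\|\le\frac{L(L+1)\cdots(L+\ell-1)}{n_1!\,n_2!\cdots}=\binom{L+\ell-1}{\ell}\frac{\ell!}{n_1!\,n_2!\cdots}\lesssim1,$$
because the last factor counts certain compositions of $W$.

Let $g$ consist of the terms of $m_\lambda h_e^{-1}$ of surplus less than $k$. In such a term the factors $p_i$, $i\ge2$, have total degree at most $2(k-1)\le W-e$. So no negative power of $p_1$ occurs, and $g$ is a symmetric function with $\|g\|\lesssim1$. Every term of $m_\lambda-gh_e=(m_\lambda h_e^{-1}-g)h_e$ has surplus at least $k$.

Finally, a product of $\ell'$ power sums, of total degree at most $W$, contains only monomials in at most $\ell'$ variables. Each has coefficient at most $W^{\ell'}\le L^{\ell'}$. This gives (i). It also shows that monomial coefficients are bounded by the norm, which gives (ii).
\qed

\subsection{Bounding the error}

For a partition $\lambda$ of $2e+1$ or $2e+2$, let $\delta_\lambda$ be the sum of $f(v)-f_0(v)$ over all $v$ of shape $\lambda$. Define
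$$\Delta=\begin{cases}X^2&\text{if }e=3,\\ X^{\lceil e/2\rceil+1}&\text{if }e\ge4.\end{cases}$$

\begin{prop}
\label{error}
We have $\sum_\lambda|\delta_\lambda|\lesssim\Delta$. Consequently, if $w(u)\in[0,e]$ depends only on the shape of $u$, then
$$\sum_{u\in S_e\cup S_{e+1}}w(u)\bigl(Y_f(u)-Y_{f_0}(u)\bigr)\lesssim\Delta.$$
\end{prop}
\pf
Extend $\delta(m_\lambda)=\delta_\lambda$ linearly. Since $f$ and $f_0$ both satisfy the covering equations, every homogeneous symmetric $g$ satisfies
$$\delta(gh_e)=\begin{cases}0&\text{if }\deg g=e+1,\\-\delta(gh_{e-1})&\text{if }\deg g=e+2.\end{cases}$$
At weight $W$, take $k=\lfloor(W-e)/2\rfloor$, except that $k=3$ when $(e,W)=(3,8)$. By Lemma~\ref{tail} and Proposition~\ref{model} (iii), the sum of $|\delta_\mu|$ over shapes of weight $W$ and surplus at least $k$ is $\lesssim X^{W-e-k}\le\Delta$. So the function $g$ of Lemma~\ref{divide} satisfies $\delta(m_\lambda-gh_e)\lesssim\Delta$.

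For $W=2e+1$, this says $\delta_\lambda\lesssim\Delta$. There are at most $2^W$ shapes, so we may sum over $\lambda$. For $W=2e+2$, the additional term $\delta(gh_{e-1})$ is $\lesssim\Delta$ by the case just proved, and we conclude in the same way.

The second statement follows because the sum is a linear combination of the $\delta_\lambda$, and each $v$ lies above at most $2^{|v|}$ vectors $u$.
\qed

\section{The case $e\ge3$}

\subsection{A sharper estimate for $e=4$}

For $e=4$, the error $\Delta$ has the same order as two quantities that we must detect. The exceptional shapes of Lemma~\ref{tail} therefore need individual attention.

\begin{lemma}
\label{four}
Let $e=4$ and $Y=Y_f-Y_{f_0}$. Then
$$\sum_{u\text{ of shape }(2,1^3)}Y(u)\le\tfrac12N^3+O(N^2)\quad\text{and}\quad\sum_{u\in S_4\cup S_5}\sigma(u)Y(u)\le O(N^2).$$
\end{lemma}
\pf
Write the two sums as $\sum w_1(\lambda)\delta_\lambda$ and $\sum w_2(\lambda)\delta_\lambda$. A shape contributes only if it has two parts exceeding 1, or a part exceeding 3.

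By Lemma~\ref{tail} (iii) and Proposition~\ref{model} (iii), $\delta_\lambda=O(N^2)$ for the shapes of weight 9 and surplus at least 3, and those of weight 10 and surplus at least 4, other than $\alpha$ and $\beta$. Summing (\ref{E2}) over $y$ of shape $(4,1,1)$ then shows $\delta_{(4,1^6)}=O(N^2)$. The six remaining shapes are the columns of Appendix~\ref{tab4}.

Sum the covering equations over $y$ of shape $(2,2,1)$, $(2,2,1,1)$, $(2,2,2)$ and $(3,2,1)$, respectively. This shows that each row $R_1,\dots,R_4$ of the table, applied to $(\delta_\lambda)$, gives $O(N^2)$. From the table,
\begin{align*}
w_1+\tfrac43R_1-\tfrac83R_2+20R_3-\tfrac83R_4&=(0,12,0,0,0,-\tfrac{16}3),\\
w_2-\tfrac83R_1-\tfrac83R_2-4R_3-\tfrac{20}3R_4&=(0,0,0,0,0,-\tfrac{16}3).
\end{align*}
Let $A_\alpha,A_\beta\ge0$ be the numbers of codewords of shapes $\alpha,\beta$. They equal $\delta_\alpha,\delta_\beta$ up to $O(N^2)$. So, up to $O(N^2)$, our sums are $12A_\alpha-\frac{16}3A_\beta$ and $-\frac{16}3A_\beta$. By (\ref{E1}), $12A_\alpha$ is at most the number of vectors of shape $(2,2,1)$, which is at most $N^3/2$.
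\qed

\subsection{The mean and variance of $Z$}

Let $\Gamma(t)=\sum s_jt^j=\bigl(\frac{1+t}{1-t}\bigr)^n$. Then $(1-t^2)\Gamma'=N\Gamma$ and $\sum_v r(v)t^{|v|}=Nt\,\Gamma/(1+t)$. These identities give, for $j\ge1$,
\begin{equation}
\label{shell}
(j+1)s_{j+1}=Ns_j+(j-1)s_{j-1},\qquad\sum_{u\in S_j}\sigma(u)=(j-1)s_{j-1}.
\end{equation}
Define $\gamma=(e-1)s_{e-1}/s_e$.

\begin{lemma}
\label{gamma}
We have $1/X\le\gamma<e/X$ and $\gamma(N+\gamma)\ge e(e-1)$.
\end{lemma}
\pf
Put $a_j=(j+1)s_{j+1}/s_j$. Then $a_0=N$ and $a_j=N+j(j-1)/a_{j-1}$. For $2\le j\le e$,
$$a_j-a_{j-1}=(j-1)\,\frac{2a_{j-2}-(j-2)(a_{j-1}-a_{j-2})}{a_{j-1}a_{j-2}}.$$
By induction, $0\le a_j-a_{j-1}\le2(j-1)/N$. Now $\gamma=e(e-1)/a_{e-1}$ with $N\le a_{e-1}\le2N$, and $N+\gamma=a_e\ge a_{e-1}$.
\qed

The boundary points have density $s_e/|B|$. In the next result, $Z$ is regarded as a random variable on the boundary points, using the normalized restriction of $\E$.

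\begin{prop}
\label{var}
The mean of $Z$ is $e+\gamma$. Its variance is at most $e+\gamma+\epsilon$, where $\epsilon\le1/10$, and where $\epsilon<\gamma$ if $e$ is even.
\end{prop}
\pf
Sums without a stated range are over $u\in S_e\cup S_{e+1}$. Since $Z(x)=\sum\sigma(u)f(x-u)$, the mean is $\sum\sigma(u)/s_e$, which equals $e+\gamma$ by (\ref{shell}). Likewise,
$$\E Z^2=\E\Bigl[f(x)\sum\sigma(u)Z(x+u)\Bigr].$$
Any codeword $x$ may be taken as the origin. By (\ref{ZY}) and Propositions~\ref{model} and \ref{error}, the inner sum is at most $\sum\sigma(u)^2+e\sum\sigma(u)+\epsilon s_e$, where $\epsilon\lesssim\Delta/s_e$ does not depend on $x$.

We have $s_e\ge X^e$. Thus $\epsilon=O(1/X)$ for $e=3$, and $\epsilon\lesssim X^{-e/5}$ for odd $e\ge5$. For even $e\ge6$ we get $X\epsilon\lesssim X^{2-e/2}\le X^{-e/6}$. For $e=4$, Lemma~\ref{four} allows $\epsilon=O(N^{-2})$. Since $\gamma\ge1/X$, the stated bounds on $\epsilon$ hold.

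To evaluate $\sum\sigma(u)^2$, count the pairs $y\preceq u$ with $y\in S_e$ and $u\in S_{e+1}$, each weighted by $\sigma(u)$:
$$\sum_{u\in S_{e+1}}r(u)\sigma(u)=\sum_{y\in S_e}\bigl[(N-r(y))\sigma(y)+r(y)\bigr].$$
Substituting $r(v)=|v|-\sigma(v)$ and using (\ref{shell}) gives $\sum\sigma(u)^2=s_e\,[e^2-(N-e-1)\gamma]$. Hence the variance is at most
$$e^2-(N-e-1)\gamma+e(e+\gamma)-(e+\gamma)^2+\epsilon=e^2+\gamma-\gamma(N+\gamma)+\epsilon.$$
Now apply Lemma~\ref{gamma}.
\qed

\subsection{Excluding every residue}

Let $\tau\in\{0,1,\dots,e\}$ satisfy $\tau\equiv-N\pmod{e+1}$. By Proposition~\ref{cong},
\begin{equation}
\label{tau}
Z\equiv e+\tau\pmod{e+1}
\end{equation}
at every boundary point. Since $N$ is even, $\tau$ is even whenever $e$ is odd. We first show that $e+\tau$ cannot be close to the mean of $Z$.

\begin{prop}
\label{near}
We have $\tau>\gamma+3/2$.
\end{prop}
\pf
Suppose $\tau\le\gamma+3/2$. Let $U$ be the set of $u\in S_{e+1}$ with $\sigma(u)=\tau$, and put $r=e+1-\tau\ge2$. For $u\in U$, (\ref{ZY}) and (\ref{tau}) give $Y_f(u)\equiv e\pmod{e+1}$. As $Y_f(u)\ge0$, this forces $Y_f(u)\ge e$. By Proposition~\ref{model} (ii),
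\begin{equation}
\label{gap}
\sum_{u\in U}\bigl(Y_f(u)-Y_{f_0}(u)\bigr)\ge|U|\,\omega(r).
\end{equation}

If $(e,\tau)=(4,1)$, then $U$ consists of the vectors of shape $(2,1^3)$, and $\omega(4)=4/N+O(N^{-2})$ by (\ref{omega}). The right side of (\ref{gap}) is then $\frac23N^3+O(N^2)$, contrary to Lemma~\ref{four}.

In the other cases, use $|U|\ge2^r\binom nr\ge(X/2)^r$ and $\omega(r)\ge1/(2X)$. With Proposition~\ref{error}, we obtain $X^{e-\tau}\lesssim\Delta$. If $e=3$, then $\tau=0$, and this is false for large $X$.

For $e\ge4$, it is enough to check that
$$\lfloor e/2\rfloor-\tau-1\ge e/7,$$
since then $1\lesssim X^{-e/7}$, which is false for large $X_0$. If $\gamma<1/2$, then $\tau\le1$, with $\tau=0$ for $e\in\{4,5\}$, and the inequality holds. If $\gamma\ge1/2$, then $e>X/2$ and $\tau\le4e/X$ by Lemma~\ref{gamma}, and again it holds.
\qed

\begin{thm}
\label{main}
There is an absolute constant $C$ such that $\Z^n$ has no perfect $e$-code with $e\ge3$ and $n\ge Ce$.
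\end{thm}
\pf
Take $C=X_0/2$, and put $\theta=\tau-\gamma$. By (\ref{tau}), $(Z-\tau+1)(Z-e-\tau)\ge0$ at every boundary point. Averaging shows that the variance of $Z$ is at least $\theta(e+1-\theta)$. By Proposition~\ref{near}, $\theta>3/2$.

\medskip\noindent
\underline{\emph{Case 1}:} $\tau\le e-1$. Then $\theta(e+1-\theta)\ge\frac32(e-\frac12)\ge e+\frac e4>e+\gamma+\frac1{10}$.

\smallskip\noindent
\underline{\emph{Case 2}:} $\tau=e$. Then $e$ is even, and $\theta(e+1-\theta)=e+\gamma(e-1-\gamma)\ge e+2\gamma$.

\medskip\noindent
Both cases contradict Proposition~\ref{var}.
\qed

\section{The case $e=2$}

For $e=2$ the covering equations determine too little for the preceding argument. We use instead the two products, and the congruences modulo 3 and 5, which Leung and Zhou \cite{LZ} introduced for linear codes. They work in the group ring of the finite group $\Z^n/\C$. That group is not available to us, so we rely on Lemma~\ref{dilate} and the mean $\E$.

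\subsection{Moments and congruences}

Here $|B|=N^2/2+N+1$. This is coprime to 6, and also to 5 when $5\mid N$. Put $\av\varphi=|B|\,\E\varphi$. The \emph{mass} of a set is $\av\cdot$ of its indicator, so $\C$ has mass 1. With $d$ ranging over the $N$ vectors of weight 1, define
$$(T_a\varphi)(x)=\varphi(x)+\sum_d\varphi(x+ad),\qquad t_a=T_af.$$
The operators $T_a$ commute and satisfy $\av{\varphi\,T_a\psi}=\av{\psi\,T_a\varphi}$. Also $t_a\ge f$ and $\av{t_a}=N+1$.

The operator $T_a^2+T_{2a}-N$ is convolution with twice the indicator of $aB$. So, for $a$ coprime to $|B|$, Lemma~\ref{dilate} gives
\begin{equation}
\label{quad}
t_a\in\{0,1\}\quad\text{and}\quad T_at_a=Nf-t_{2a}+2.
\end{equation}
It also gives $\av{t_2t_4}=1$, because codewords do not differ by $2w$ with $0<|w|\le3$. Define
$$G=T_1t_2,\qquad H=T_1t_4.$$
These functions take integer values in $[0,N+1]$, and $\av G=\av H=(N+1)^2$.

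\begin{lemma}
\label{mom}
We have
\begin{gather*}
\av{G^2}=3N^2+2N+1,\qquad\av{GH}=(N+1)(2N+1),\qquad\av{Ht_1}=3N+1,\\
3N^2+2N+1\le\av{H^2}\le3N^2+3N+1.
\end{gather*}
Moreover, at every point,
\begin{align}
\label{m3}
G+t_3&\equiv2N+2+Nt_1\pmod3,\\
\label{m5}
H+t_5&\equiv2(N+1)^3-2NG+(N^2+N)t_1\pmod5.
\end{align}
\end{lemma}
\pf
By (\ref{quad}), $\av{Ht_1}=\av{t_4(Nf-t_2+2)}=3N+1$. Similarly, for $a,b\in\{2,4\}$,
$$\av{T_1t_a\cdot T_1t_b}=N\av{t_at_b}-\av{f\cdot T_2T_aT_bf}+2(N+1)^2.$$
Using (\ref{quad}) again, $\av{f\cdot T_2T_aT_bf}$ equals $3N+1$, $2N+1$ and $3N+2-\av{t_2t_8}$ for $(a,b)=(2,2)$, $(2,4)$ and $(4,4)$, respectively. As $1\le\av{t_2t_8}\le N+1$, the moments follow. Repeated use of (\ref{quad}) also gives
\begin{align*}
T_1^3f&=Nt_1-G+2(N+1),\\
T_1^5f&=(N^2+N)t_1-2NG-H+2(N+1)^3.
\end{align*}
The congruences follow from $T_1^p\equiv T_p\pmod p$.
\qed

\subsection{Dimensions divisible by 3 or 5}

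\begin{prop}
\label{div3}
If $3\mid N$, then $N\le10$.
\end{prop}
\pf
By (\ref{m3}), $k=G-2+t_3$ is a multiple of 3, and so is nonnegative. Also $\av k=N$.

The value $G(x)$ counts the representations of codewords as $x+y+2y'$ with $|y|,|y'|\le1$. The codeword within distance 2 of $x$ contributes at most 2. Those with $c-x$ of shape $(3)$ contribute at most 1 in all, by (\ref{quad}). Those with $c-x$ of shape $(2,1)$ contribute 1 each, and there are at most $N/2$ of them, since each of their balls contains two neighbours of $x$. Thus $k\le N/2+2$. By Lemma~\ref{mom},
$$(N-1)^2=\av{(G-2)^2}\le\av{k^2}+\av{t_3}\le N(N/2+2)+N+1,$$
which gives $N\le10$.
\qed

\begin{prop}
\label{div5}
We have $5\nmid N$.
\end{prop}
\pf
Suppose $5\mid N$, so that $t_5\in\{0,1\}$. By (\ref{m5}), $k=H-2+t_5$ is a nonnegative multiple of 5. We have $k\le N$ and $\av k=N$. Lemma~\ref{mom} gives $\av{kt_1}=N-1+\av{t_1t_5}\ge N$. Equality must hold, so
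\begin{equation}
\label{null}
\av{k(1-t_1)}=0\quad\text{and}\quad\av{t_1t_5-f}=0.
\end{equation}

Next, $\av{(H-2)^2}\ge(N-1)^2$, which gives $\av{k(k-2t_5)}\ge N(N-3)$. If $k\ne N$, then $k-2t_5\le N-5$. If $k=N$, then $H=N+1$ and $t_5=1$, so $k-2t_5=N-2$. Hence the set where $k=N$ has mass at least $2/3$. By (\ref{null}), it consists of codewords, apart from a set of mass zero.

Call a codeword \emph{full} if $H=N+1$ there, that is, if $t_4=1$ at all its neighbours. Join two codewords if their difference has shape $(4,1)$. Each codeword is joined to at most $N$ others, since $H\le N+1$. A full codeword is joined to exactly $N$ others. Indeed, differences of shape $(1)$ and $(3)$ are excluded by the minimum distance, and those of shape $(5)$ by $t_5\le1$.

The full codewords have mass greater than $1/2$, so a positive mass of edges have both ends full. Let $c$ and $c'=c+4d+d'$ be such a pair, and put $x=c+5d$. Then $t_5(x)=1$, and $t_1(x)=0$ because $|x-c'|=2$. Also $t_4=1$ at the two neighbours $x-d=c+4d$ and $x+d'=c'+d$ of $x$. So $H(x)\ge2$ and $k(x)>0$. This happens on a set of positive mass, contrary to (\ref{null}).
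\qed

\subsection{The remaining dimensions}

\begin{prop}
\label{rest}
If $N$ is coprime to $15$, then $N\le12$.
\end{prop}
\pf
Let $U_1$ and $U_3$ be the sets of points $c+d$ and $c+3d$, respectively, where $c\in\C$. They are disjoint from each other and from $\C$, and each has mass $N$. The set $U$ of all other points has mass $N(N-2)/2$.

By the minimum distance, $G=1$ on $\C$ and $G=2$ on $U_1$. Hence the contributions of $U_3\cup U$ to $\av G$ and $\av{G^2}$ are $N^2$ and $3N^2-2N$. Note also that $H\ge1$ on $\C\cup U_3$, and that the contribution of non-codewords to $\av{t_5}$ is at most $N$. Below we ignore sets of mass zero, and write $H[R]$ for the contribution of a set $R$ to $\av H$.

\medskip\noindent
\underline{\emph{Case 1}:} $N\equiv1\pmod3$. By (\ref{m3}), $G\equiv0$ on $U_3$ and $G\equiv1$ on $U$. So $(G-1)(G-4)$ is at least $-2$ on $U_3$ and at least $0$ on $U$. Its total over $U_3\cup U$ is exactly $-2N$. Therefore $G=3$ on $U_3$ and $G\in\{1,4\}$ on $U$. From $\av G$, the set $R\subseteq U$ where $G=4$ has mass $N(N-4)/6$.

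Now $H[U_1]=3N+1-H[\C]\ge2N$ and $H[U_3]\ge N$. So
$$3H[R]=\av{(G-1)H}-H[U_1]-2H[U_3]\le N^2-3N.$$
By (\ref{m5}) and Appendix~\ref{tab2}, $H+t_5\ge3$ on $R$. Thus $H[R]\ge N(N-4)/2-N$, and it follows that $N\le12$.

\medskip\noindent
\underline{\emph{Case 2}:} $N\equiv2\pmod3$. The same argument, applied to $G(G-3)$, gives $G=2$ on $U_3$ and $G\in\{0,3\}$ on $U$. The set $R\subseteq U$ where $G=0$ has mass $N(N-2)/6$.

Suppose first that $N\equiv2,3\pmod5$. Then $H+t_5\ge3$ on $R$, so $H[R]\ge N(N-2)/2-N$. On the other hand,
$$3H[R]=\av{(3-G)H}-2H[\C]-H[U_1]-H[U_3]\le N^2-N.$$
Hence $N\le10$.

Finally, suppose that $N\equiv1,4\pmod5$. Where $t_5=0$, Appendix~\ref{tab2} shows that $(H-3)^2\ge4$ on $U$ and $(H-3)^2\ge1$ on $U_1\cup U_3$. The non-codewords with $t_5\ne0$ have mass at most $N$. With Lemma~\ref{mom}, we get
$$2N(N-2)+2N-4N\le\av{(H-3)^2}\le\tfrac32N^2+4.$$
So again $N\le12$.
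\qed

\begin{thm}
\label{two}
For every $n\ge3$, there is no perfect $2$-code in $\Z^n$.
\end{thm}
\pf
Propositions~\ref{div3}, \ref{div5} and \ref{rest} exclude all even $N\ge10$. The dimensions $n=3,4$ are covered by Theorem~\ref{known} (ii).
\qed

\begin{cor}
\label{final}
There is an absolute constant $n_0$ such that $\Z^n$ has no perfect $e$-code with $n\ge n_0$ and $e\ge2$. Only finitely many pairs $(n,e)$ with $n\ge3$ and $e\ge2$ can admit a perfect code.
\end{cor}
\pf
Choose $n_0\ge876$ so that $n/C\ge\sqrt{2n+40}$ for all $n\ge n_0$. The radii $2\le e\le n/C$ are excluded by Theorems~\ref{main} and \ref{two}, and larger radii by Theorem~\ref{known} (iii). For each of the remaining dimensions, Theorem~\ref{known} (i) bounds $e$.
\qed

We have not proved the Golomb--Welch conjecture in full. A counterexample, if there is one, must have
\begin{itemize}
\item $6\le n<n_0$, and
\item $e\ge3$, with $e>n/C$ and $e$ bounded in terms of $n$.
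\end{itemize}
The constants $C$ and $n_0$ are computable from the proof, but our estimates are generous and we have not evaluated them. It would be interesting to sharpen Proposition~\ref{error} enough to bring the remaining pairs within reach of a search.

\section*{Appendices}
\appendix

\section{\large Coefficients used in Lemma~\ref{four}}
\label{tab4}

For $v$ of the shape heading a column, the rows $R_i$ count the vectors $y\preceq v$ of the given shape. The row $w_1$ is the sum of $\sigma(v-u)$ over $u\preceq v$ of shape $(2,1^3)$. The row $w_2$ is the sum of $\sigma(u)\sigma(v-u)$ over $u\preceq v$ with $|u|,|v-u|\in\{4,5\}$.
$$
\begin{array}{|l|cc|cccc|}
\hline
 &(2^2,1^5)&\alpha&(2^2,1^6)&(2^3,1^4)&(3,2,1^5)&\beta\\
\hline
R_1:\ (2,2,1)&5&12&0&0&0&0\\
R_2:\ (2,2,1,1)&10&18&15&30&10&18\\
R_3:\ (2,2,2)&0&1&0&1&0&1\\
R_4:\ (3,2,1)&0&0&0&0&5&8\\
\hline
w_1&20&24&40&60&40&44\\
w_2&40&84&40&84&60&100\\
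\hline
\end{array}
$$
Note: Row $R_1$ comes from (\ref{E1}), so it involves only the shapes of weight 9.

\section{\large Residues of $H+t_5$ modulo 5, from (\ref{m5})}
\label{tab2}
$$
\begin{array}{|l|cccc|}
\hline
N\bmod5&1&2&3&4\\
\hline
G=0,\ t_1=0&1&4&3&0\\
G=2,\ t_1=0&2&1&1&4\\
G=3,\ t_1=0&0&2&0&1\\
G=4,\ t_1=0&3&3&4&3\\
G=2,\ t_1=1&4&2&3&4\\
\hline
\end{array}
$$

\end{document}
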